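# Local Finiteness of Reflections in Three-Dimensional Subanalytic Billiards

Claude

*Autonomous unpublished manuscript*

**Abstract.** This article proves that a billiard trajectory in a subanalytic domain of three-dimensional Euclidean space has only finitely many reflections in any bounded interval of time. The boundary may have arbitrary singularities, including cusps, horns and conical points. No convexity or non-degeneracy is assumed. The proof constructs vector fields that point into the domain and almost expand distances at every scale. They yield a decreasing energy, which forces a trajectory with accumulating reflections to bounce along a single smooth wall. The energy of these bounces then cannot vanish as fast as accumulation requires.

## 1 Introduction

The law of reflection determines the motion of a billiard ball only as long as its reflections do not accumulate. Trajectories with infinitely many reflections in finite time exist in strictly convex $C^2$ tables [7] and in $C^\infty$ tables [18]. The *local finiteness problem* asks which tables have no such trajectories.

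The known answers are mainly of two kinds. The first assumes that all obstacles are convex [2, 4, 5, 19]. The second allows focusing walls, but requires a regular boundary or walls that meet transversally [1, 6, 7, 12]. Neither covers all solids described by polynomial inequalities. In such a solid, a focusing wall can be tangent to another wall, and curvature can be unbounded, as in the bent horn $x^2+(y-z^2)^2<z^6$, $z>0$. This article settles the problem for all these solids.

**Theorem 1 (Local finiteness).** *Let $M\subset\mathbb R^3$ be a closed subanalytic set of dimension at most two. Every billiard trajectory of finite length with mirror $M$ has finitely many reflections.*

In particular, a trajectory in a semialgebraic solid continues forever unless, after finitely many reflections, it hits a singular point or meets the boundary tangentially. The theorem also applies to a planar rigid body with subanalytic shape in a subanalytic container, since its configuration space is flat and three-dimensional. Frictionless elastic impacts at regular configurations cannot accumulate, even at a configuration where the body is jammed.

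The proof has three ingredients:

1. Vector fields that point into a moving planar domain, almost expand distances, and decrease a given potential (Section 3).
2. A rescaled energy that decreases along trajectories at all scales of a singularity (Section 4).
3. A lower bound on the energy of small bounces that tolerates a second wall arbitrarily close to the first (Section 5).

## 2 Background: Billiards and Definable Families

### 2.1 Trajectories

A *trajectory* is a unit speed curve $q:I\to\mathbb R^3$ on an open interval such that $q^{-1}(M)$ is locally finite in $I$ and $q$ is straight elsewhere. At each time in $q^{-1}(M)$, the set $M$ is a smooth surface near $q$, and the velocity is transversal to $M$ and reflected in it.

Suppose that Theorem 1 fails. After reversing time if necessary, there is a trajectory $q(s)$, $0<s<s_0$, with $q(0^+)=0$, whose reflections accumulate at $s=0$. This trajectory is fixed throughout. Intersecting with a ball makes $M$ compact.

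### 2.2 Definable Germs

*Definable* refers to the polynomially bounded o-minimal structure $\mathbb R_{an}^{\mathbb R}$, which contains the bounded subanalytic sets and all real powers [13]. All statements concern small $t>0$. Put $\tau=\log t$, and let a prime denote $d/d\tau$. The letters $c,C,\gamma$ denote positive constants that may change from line to line.

A definable germ $f(t)$, scalar or vectorial, is called an *arc*. A nonzero arc has an *exponent* $\alpha$ such that $f/t^\alpha$ has a nonzero limit and $f'=\alpha f+o(|f|)$. Thus arcs converge or diverge at a power rate, and all derivatives of $f$ are $O(|f|)$.

**Lemma 2 (Uniformity).** *Let $A_t$ be a definable family.*

(a) *A definable condition that holds along every arc in $A_t$ holds on $A_t$ for all small $t$.*

(b) *Let $f,g$ be definable. Suppose that for every $L$, $f\le1/L$ on $\{g\le L\}$ for all small $t$. Then $f\le t^\gamma$ on $\{g\le t^{-\gamma}\}$ for some $\gamma>0$.*

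*Proof.* Part (a) is definable choice. In (b), the admissible bound on $t$ is a positive definable function of $L$, so it exceeds $L^{-C}$ for large $L$. ∎

**Theorem 3 (Preparation [11, 16]).** *Given finitely many definable functions of $(t,\eta)$, their domain splits, for small $t$, into finitely many arcs and open cells between arcs. Each cell has an arc $\theta(t)$ outside it such that each function is zero or equals*
$$t^\alpha|\eta-\theta|^\beta\,u(m_1,\dots,m_k).$$
*Here the $m_j$ are bounded monomials in $t$ and $|\eta-\theta|$, and $u$ is analytic and nonzero near the closure of their range.*

### 2.3 Sheets and Collars

Let $M_t$ be a definable family of compact subsets of the $Y$-plane of dimension at most one. A *marking* is a finite set of arcs $b(t)$, including $0$, whose removal splits $M_t$ into finitely many disjoint *sheets*. A sheet is a graph of slope at most one over an interval of a coordinate axis. It is analytic in $t$ and its abscissa $\eta$, and its ends are marked. Put
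$$r=\Big(\sum_b|Y-b|^{-2}\Big)^{-1/2}.$$

*Local units* at $(t_1,Y_1)$ are the coordinates $\tau-\tau_1$ and $(Y-b(t))/r(t_1,Y_1)$, where $b$ is a nearest marked point. A function $f$ is *tame* if its derivatives up to order five in local units are $O(|f|)$.

**Lemma 4 (Tame markings).** *Given finitely many definable functions on $M_t$, there is a marking for which they are tame and the sheets have bounded derivatives in local units. This remains true if further arcs are marked.*

*Proof.* Prepare the functions and the slopes, and mark the ends of all cells. Since $\theta$ lies outside its cell, the nearest marked point $b$ is at distance $O(|\eta-\theta|)$. So the arc $b_\eta-\theta$ and its derivatives are $O(|\eta-\theta|)$. Hence $|\eta-\theta|$ is tame, and so are the prepared functions. Derivatives of a sheet that involve $\eta$ are controlled by its slope. The others are bounded by integrating the slope from the nearest marked abscissa. ∎

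Each side of a sheet has a unit normal $\nu$ and a *gap* $h\in(0,\infty]$, the distance along $\nu$ to the next point of $M_t$. Markings are always chosen so that each gap is tame or identically infinite.

For a small constant $\kappa$, the *collar* of a side consists of the points $\text{foot}+n\nu$ with $0\le n\le\min(h,\kappa r)$. It has coordinates $(\eta,n)$, and functions on the sheet are extended constantly along normals. The sheet is its *floor*. The curve $n=h$, where present, is its *ceiling*, and has slope $O(\kappa)$ relative to the floor. A point lies in at most two collars, and then their normals are nearly opposite.

An *inner annulus* is $t^{\gamma_1}\le\varrho\le r_0$, where $\varrho=|Y-Y_*|$ and $Y_*$ is a limit of marked points. The *outer annulus* is $1/r_0\le\varrho\le t^{-\gamma_1}$, where $\varrho=|Y|$. For small $\gamma_1$ and $r_0$, one has $r\asymp\varrho$ on each annulus.

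**Lemma 5 (Monomial forms).** *Let $f$ be definable on $M_t$.*

(a) *For large $N$, every sheet within $t^N$ of a marked point $b$ ends at $b$. There $f$ is zero or $\pm Ct^\alpha|\eta-b_\eta|^\beta(1+o(1))$, with logarithmic derivatives $\alpha+o(1)$ and $\beta+o(1)$.*

(b) *For small $\gamma_1,r_0$, on each piece of a sheet in an annulus, $f$ is zero or $f\asymp\pm t^\alpha r^\beta$, with $\partial_\tau\log|f|=\alpha+o(1)$.*

*Proof.* For (a), the distance from $b$ to a sheet is an arc, so it is zero or exceeds $t^N$. Preparing $f$ together with $\eta-b_\eta$ forces $\theta=b_\eta$ on the cells adjacent to $b$. For (b), no cell boundary meets the annulus, and $|\eta-\theta|$ is comparable to $r$ or to a power of $t$. In both parts, differentiate the prepared form. ∎

## 3 Inward Vector Fields

### 3.1 Expansion and Descent

A vector field $F(\tau,Y)$ is *inward* if it has the following properties:

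- It is $C^1$ up to each side of each sheet, and $\nabla F$ is bounded.
- It extends continuously by $b'$ to the marked points.
- On each side of a sheet, $F\cdot\nu$ is at least the normal velocity of the sheet.

The two sides of a sheet may carry different values of $F$. The notation $\nabla F\ge-\frac18$ refers to the symmetric part of $\nabla F$.

A *potential* is a definable function $V=G(t)\cdot Y+k|Y|^2+V_0(t)$ with constant $k>0$. Let $V_f$ be its restriction to a floor, and put $S=|\partial_\eta V_f|$. Refine the marking so that $\partial_\eta V_f$ is tame and the critical point of $V$ is marked. Then $|\nabla V|\gtrsim r$.

A point of a collar is *low* if $n\le\kappa r/2$ and $\nu\cdot\nabla V\ge\frac9{10}|\nabla V|$. At low points, $V-V_f\asymp|\nabla V|n$. The possible descent of $V$ is measured by
$$\mu=\begin{cases}|\nabla V|n+S\min(r,S)&\text{at low points},\\ |\nabla V|\,r&\text{elsewhere}.\end{cases}$$

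**Lemma 6 (Levels).** *There are finitely many arcs $V_i$, called levels, such that $\min_i|V-V_i|$ is $O(|\nabla V|n+rS)$ at low points and $O(\mu)$ elsewhere.*

*Proof.* Take the values of $V$ at the marked points, and at the points of the sheets above marked abscissae. The second bound is immediate. For the first, use the prepared form $S\asymp t^\alpha|\eta-\theta|^\beta$.

If a marked abscissa lies within $|\eta-\theta|/2$ of $\eta$, integrate $S$ up to the nearest one. Otherwise $|\eta-\theta|\lesssim r$. In that case integrate to an end of the cell, towards $\theta$ if $\beta>-1$ and away from $\theta$ if $\beta<-1$. If $\beta=-1$, then $|\eta-\theta|$ varies by a bounded factor on the cell, because no arc is comparable to $t^\alpha\log t$. Each case gives $O(rS)$. ∎

Along an arc $Y(t)$, the symbol $\mathrm{err}$ denotes a term that is $O(1+|Y|^2)$, and is $o(1)$ if $Y$ is bounded.

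**Lemma 7 (Inward fields).** *Let $\kappa$ be sufficiently small.*

(a) *There is a definable inward field with $\nabla F\ge-\frac18$ and $|F|+|\partial_\tau F|=O(t^\gamma)$ on any given bounded set.*

(b) *Let $V$ be a potential. For every small $\delta>0$ there are $\epsilon>0$ and a definable inward field on $|Y|\le t^{-\epsilon}$ with $\nabla F\ge-\frac18$ such that, along every arc,*
$$\partial_\tau V+F\cdot\nabla V\le V'-c\delta\mu+\mathrm{err},\qquad |F|^2+|\partial_\tau F|^2\le C\delta^2\mu+\mathrm{err}.$$
*Here $V'$ is the derivative along the arc, and $c,C$ do not depend on $\delta$ or the arc.*

*Proof Summary (Appendix A).* An arc at distance $t^\alpha$ from a marked point $b$ has velocity close to $b'+\alpha(Y-b)$. This expanding field is therefore almost tangent to all sheets. It is corrected in the collars, and a small downhill component is added. ∎

### 3.2 The Tangent Direction

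**Proposition 8 (Tangent direction).** *There is a unit vector $v_0$ with $dq/ds=v_0+O(s^\gamma)$.*

*Proof.* In this proof $t=|q|$. Project the sets $t^{-1}M\cap\mathbb S^2$ stereographically from a direction outside the tangent cone of $M$. This gives a bounded planar family. Take $F$ from Lemma 7(a), cut it off far from the family, and regard $X=\partial_\tau+F$ as a vector field on $\mathbb R^3$.

Let $v=dq/ds$, with radial component $v_r$, and put $J=X\cdot v$. Since $F$ is inward, $J$ does not decrease at reflections. The Euclidean metric is $t^2(d\tau^2+g_{\mathbb S^2})$ and the projection is conformal. So between reflections
$$dJ/ds=v\cdot(\nabla X)v\ge1-\tfrac18(1-v_r^2)-O(t^\gamma).$$
Since $J(0^+)=0$ and $t\le s$, the quotient $u=J/t=v_r+O(t^\gamma)$ is at least $3/4$. Thus $t$ increases along the trajectory, $t\asymp s$, and
$$t\,du/ds\ge\tfrac78(1-u^2)-O(t^\gamma).$$
The bounded function $1-u$ therefore satisfies $(1-u)'\le-(1-u)+O(t^\gamma)$, which gives $1-v_r=O(t^\gamma)$. Integrating the angular velocity shows that $q/|q|$, and hence $v$, converges at a power rate. ∎

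## 4 Rescaled Energy

From now on $t$ is the coordinate along $v_0$, and $M_t$ is the planar section of $M$ at height $t$. The trajectory is a graph $x(t)\in\mathbb R^2$ with $\dot x=dx/dt=O(t^\gamma)$.

Fix a marking $\mathcal C$ of $M_t$. The *order of contact* with an arc $\Gamma\to0$ is
$$a(\Gamma)=\sup\Big\{a:\int_0^t|\dot x-\dot\Gamma|^2\,dt=O(t^{2a-1})\Big\}.$$
Choose $\Gamma\in\mathcal C$, tending to $0$, of maximal order. Then $a(\Gamma)\ge a(0)>1$.

### 4.1 The Energy Identity

Let $\pi=\dot x/\sqrt{1+|\dot x|^2}$ and $H(\pi)=-\sqrt{1-|\pi|^2}$. At a reflection from a wall moving with velocity $W$,
$$\Delta\pi=J\nu,\qquad\Delta H=J\,\nu\cdot W,\qquad J>0.\tag{1}$$
Define $\pi_\Gamma$ likewise from $\dot\Gamma$. Put $y=x-\Gamma$, $p=\pi-\pi_\Gamma$ and
$$K(t,p)=H(\pi_\Gamma+p)-H(\pi_\Gamma)-\dot\Gamma\cdot p.$$
Between reflections, $\dot y=\partial_pK$ and $\dot p=-\dot\pi_\Gamma$, where $\dot\pi_\Gamma=\ddot\Gamma+o(|\ddot\Gamma|)$.

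For $a>1$, rescale by
$$Y=t^{-a}y,\qquad\Pi=t^{1-a}p,\qquad P=\Pi-aY,\qquad G=t^{2-a}\dot\pi_\Gamma.$$
Write $t^{2-2a}K=\frac12|\Pi|^2+R(\tau,\Pi)$. Then $R$ and $\partial_\tau R$ are $O(t^\gamma|\Pi|^2)$, and $R_\Pi=O(t^\gamma|\Pi|)$. With $\lambda=2a-1$, $k=a(a-1)/2$ and $V=G\cdot Y+k|Y|^2$, the equations become
$$Y'=P+R_\Pi,\qquad P'=-\nabla V-\lambda P-aR_\Pi.$$

**Lemma 9 (Energy identity).** *Let $F$ be inward for the rescaled sections. The energy $e=\frac12|P|^2+R+V-F\cdot P$ does not increase at reflections. Between them,*
$$e'=\partial_\tau V+F\cdot\nabla V-\lambda|P|^2-P\cdot(\nabla F)P+(\lambda F-\partial_\tau F)\cdot P+O\big(t^\gamma(|P|^2+|Y|^2+|F|^2)\big).$$

*Proof.* By (1), the jump of $e$ is a positive multiple of $\nu\cdot(W_Y-F)\le0$, where $W_Y$ is the rescaled wall velocity. The identity follows by differentiation. In it, the potentially large terms $\pm G\cdot R_\Pi$ from $V'$ and $R'$ cancel. ∎

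### 4.2 Dissipation

Suppose that $a(\Gamma)$ is finite, and rescale with $a=a(\Gamma)$. The Cauchy–Schwarz inequality gives $|Y|\le t^{-o(1)}$. Take $F$ from Lemma 7(b), with $\delta$ small.

**Proposition 10 (Dissipation).** *After subtracting a level from $V$, the trajectory satisfies $|e|\le t^{-o(1)}$ and $|F|^2\le C\delta^2\mu+t^\gamma$. Moreover, $\tilde e=e-t^\gamma/\gamma$ satisfies*
$$\tilde e'\le-c(|P|^2+\mu).\tag{2}$$

*Proof.* Between reflections, $e'$ is a definable function $\Phi(t,Y,P)$. Consider an arc in phase space, not necessarily a motion, with $|Y|\le t^{-\epsilon}$ and $|p|\le t^\gamma$. Assume $\epsilon<a-1$. Let $\hat e$ be the value of $e$ along this arc, and put $B=\hat e-V$. Since $|B|\lesssim t^{2-2a}$,
$$V'=\hat e'-B'\le\hat e'+(2a-2)B_++o(1+|B|).$$
Also $|B|\le\frac34|P|^2+C|F|^2+\mathrm{err}$, and $2a-2=\lambda-1$. For small $\delta$, Lemmas 7 and 9 give
$$\Phi\le\hat e'-c(|P|^2+\mu)+\mathrm{err}.\tag{3}$$

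Let $V_i$ be the level nearest to $e$. Put $\Delta=e-V_i$ and $\zeta=\log|\Delta|/|\tau|$, which is bounded above. Fix a small $\vartheta>0$, and consider the region $|Y|\le t^{-\vartheta/4}$, $|\Delta|\ge t^{-\vartheta}$. There Lemma 6 gives $|P|^2+\mu\gtrsim|\Delta|$. So (3) implies
$$\Phi-V_i'\le-\zeta\Delta-c|\Delta|$$
along arcs. This holds uniformly, by Lemma 2(a) applied to finitely many short ranges of $\zeta$. Along the trajectory, within this region, it follows that
$$\zeta'\le-c/|\tau|\ \text{ if }\Delta>0,\qquad\zeta'\ge c/|\tau|\ \text{ if }\Delta<0.$$

The value of $\zeta$ midway between two consecutive levels has derivative $O(\tau^{-2})$. Hence $e$ crosses each half of each band $|\Delta|\ge t^{-\vartheta}$ only downwards, and its jumps go the same way. It cannot remain in one half as $\tau\to-\infty$, since $\int d\tau/|\tau|$ diverges. Therefore $|e-V_i|\le t^{-o(1)}$ for one fixed $i$. Subtracting $V_i$ from $V$ changes neither $F$, nor $\mu$, nor the motion.

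Along arcs with $Y$ and $\hat e$ bounded, $\hat e'\to0$. Lemma 2(b) now turns (3), and the bound on $F$, into the stated estimates. ∎

## 5 Bouncing on a Single Floor

This section uses the unscaled sections $M_t$. Let $\xi$ be an arc of exponent $a_0>1$, and let $\ell(t)>0$. Put
$$g_0=t^2|\ddot\xi|/\ell,\qquad u=1+t|\dot x-\dot\xi|/\ell.$$
These measure the apparent gravity and the speed in the frame of $\xi$ at scale $\ell$. When $h=\infty$, read $\log h$ as $0$.

**Lemma 11 (Bounces persist).** *The trajectory cannot stay in one collar for all small $t$ if the following hold for some positive function $m$ on the floor.*

- (B1) *Near the trajectory, the floor, $\log h$ and $\log m$ have bounded derivatives in the coordinates $z=t/t_1$, $Z=(x-\xi(t))/\ell(t_1)$, uniformly in $t_1$.*
- (B2) *$n=o(\ell)$, $u^2=o(g_0)$ and $\nu-\ddot\xi/|\ddot\xi|\to0$.*
- (B3) *$(h/m)'\ge0$ just before and just after each reflection at the ceiling.*
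- (B4) *$\int_\tau^{\tau_0}u\,d\tau=O(\log1/\ell)$ and $\int_\tau^{\tau_0}|(\log m)'|\,d\tau=o(\log1/\ell)$.*

*Proof.* Regard $n,h,m$ as functions on $\mathbb R^3$. Let $v$ be the unit velocity and $\partial$ the derivative along the trajectory. Let $\mathbf n$ be the unit vector along $\nabla n-n\nabla\log h$, which is normal to both floor and ceiling. Define
$$v_T=v-(v\cdot\mathbf n)\mathbf n,\quad g=-\operatorname{Hess}n(v_T,v_T),\quad\rho=\partial\log m,\quad w=\partial n-\rho n,\quad E=\tfrac12w^2+gn.$$

*Reflections.* At the floor, $n=0$ and $w$ changes sign, so $E$ is continuous. At the ceiling, $v_T$ and $g$ are continuous and $w^+<w^-$. Since $v_T$ is the mean of the two velocities, (B3) gives $w^++w^-=2m\,d(h/m)(v_T)\ge0$. So $E$ does not increase.

*Flights.* Work in the coordinates $(z,Z)$, measuring $n$ in units of $\ell$ and travel time in units of $t_1$. Put $\Lambda=t_1^2\ddot\xi/\ell$. Straight lines satisfy $\partial^2Z=-v_z^2\Lambda$. So the Euclidean Hessian is
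$$\operatorname{Hess}n(A,B)=D^2n(A,B)-A_zB_z\,\Lambda\cdot\nu,$$
where $D$ denotes coordinate derivatives. Moreover, $D^2n(\nu,\cdot)=0$ because $|\nabla_Zn|=1$.

Let $\tilde{\mathbf n}=(\ell/t_1)\mathbf n$. Since $|\dot\xi|\asymp g_0\ell/t_1\to0$, the $z$- and $Z$-components of $\tilde{\mathbf n}$ are $o(1/g_0)$ and $\nu+o(1)$. Their derivatives are $o(u/g_0)$ and $O(u)$. Write $v=v_T+\sigma\tilde{\mathbf n}$. Then $|\sigma|\lesssim|w|+un\lesssim u$ and $\partial\sigma=O(g_0)$. Hence the components of $v_T$ have derivatives $o(1)$ and $O(g_0)\nu+o(g_0)$.

Now differentiate $g=(v_T)_z^2\Lambda\cdot\nu-D^2n(v_T,v_T)$. By (B2), the terms $\Lambda\cdot\partial\nu$ and $D^3n(v,v_T,v_T)$ are $o(g_0u)$. This gives
$$g=(1+o(1))g_0,\qquad\partial g=(a_0-2+o(u))g.$$
In particular $|\sigma|\lesssim\sqrt E$. The Hessian formula also gives $\partial^2n=-g+o(u|\sigma|)$. Since $m$ is constant along normals, $\partial^2m/m=o(g_0)$. Consequently
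$$\partial E=-\rho w^2+(\partial g+\rho g)n+o(uE)\le\big((a_0-2)_++2|\rho|+o(u)\big)E.$$

In the original units, $E$ is positive and independent of $t_1$. Integrating backwards with (B4) gives $E\gtrsim t^{(a_0-2)_+}\ell^{o(1)}$. On the other hand, (B2) gives $E\lesssim\ell\,t^{a_0-2}$. So $\ell^{1-o(1)}\gtrsim t^{(2-a_0)_+}$. But $g_0\to\infty$ means $\ell=o(t^{a_0})$, and $a_0>1>(2-a_0)_+$. This is a contradiction. ∎

## 6 Finiteness of Reflections

This section shows that the hypotheses of Lemma 11 hold in every case. When $a=a(\Gamma)$ is finite, $\tilde e$ has a limit $e_\infty\in(-\infty,+\infty]$ as $t\to0$, by (2).

### 6.1 Fast Convergence

**Lemma 12 (No fast convergence).** *It is impossible that $a$ and $e_\infty$ are finite and $e_\infty-\tilde e=O(t^\gamma)$ for some $\gamma>0$.*

*Proof.* By (2), $\int_{-\infty}^\tau|Y'|^2=O(t^\gamma)$. So $Y$ converges at a power rate to some $Y_*$, and $\xi=\Gamma+t^aY_*$ satisfies $a(\xi)>a$. By maximality of $\Gamma$, every arc of $\mathcal C$ is at distance $\gtrsim t^a$ from $\xi$. Since $0\in\mathcal C$, the exponent $a_0$ of $\xi$ lies in $(1,a]$.

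Take $\ell=t^{a+\gamma}$, with $\gamma$ so small that
$$|x-\xi|=o(\ell),\qquad\int_{-\infty}^\tau(u-1)^2\,d\tau=O(t^\gamma).\tag{4}$$
Then $g_0\to\infty$. Some sheet of $\mathcal C$ carries infinitely many reflections on one side. Its distance from $\xi$ is an arc, hence is $o(\ell)$. The trajectory therefore stays in its collar with $n=o(\ell)$, and (B1) holds.

In the coordinates $(\tau,\eta-\xi_\eta,n/h)$, both floor and ceiling are coordinate surfaces. (Use $n$ in place of $n/h$ if $h=\infty$.) Write the two tangential coordinate fields as $T$ and $\partial_\tau+W$. At scale $\ell$, the fields $T,W$ and their first derivatives are bounded.

Let $\hat p,\hat K$ be the quantities $p,K$ formed with $\xi$, measured in the velocity unit $\ell/t$. By (1), $T\cdot\hat p$ and $\hat K-W\cdot\hat p$ are continuous at reflections. Between them,
$$(T\cdot\hat p)'=-g_0\big(T\cdot\ddot\xi/|\ddot\xi|+o(1)\big)+O(u^2),\qquad(\hat K-W\cdot\hat p)'=O(g_0u+u^2).$$
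By the second equation, a large value $U$ of $u$ persists, up to a constant factor, for a $\tau$-interval of length $\gtrsim\min(U/g_0,1)$. With (4), this gives $u^2=o(g_0)$.

Integrate the first equation over intervals of length between $1$ and $3$ with $u\le2$ at both ends. It follows that the limit of $T$ is orthogonal to the limit direction of $\ddot\xi$. So the limit $\nu_*$ of $\nu$ is that direction or its opposite. There are two cases for the sign.

- If the ceiling is hit infinitely often, exchange floor and ceiling if necessary.
- Otherwise $\nu_*\cdot\hat p$ has only positive jumps. The opposite sign would give it derivative at least $g_0/2-O(u)$, which the same integration excludes.

Thus (B2) holds.

If the ceiling is hit finitely often, take $m=1$. Otherwise $h\asymp t^\alpha$ near the trajectory, with $\alpha>0$. Then take $m=h/t^\alpha$, so that $(\log m)'=o(1)+O(u-1)$. In both cases (B3) holds for small $t$, and (4) gives (B4). This contradicts Lemma 11. ∎

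### 6.2 Slow Drift

**Lemma 13 (No finite order).** *The order $a(\Gamma)$ is infinite.*

*Proof.* Suppose it is finite. If $e_\infty$ is finite, put $e_*=e_\infty$ and $D=e_\infty-\tilde e$. Otherwise put $e_*=0$ and $D=\tilde e$.

*Slow times.* There are times $\tau_j\to-\infty$ with
$$D=t^{o(1)},\qquad|P|^2+\mu=o(D).$$
If this failed in the first case, (2) would give some $\vartheta>0$ with $D'\ge c\vartheta D$ whenever $D\ge t^\vartheta$. Then $D=O(t^\gamma)$, contrary to Lemma 12. If it failed in the second case, (2) would give $\tilde e\gtrsim t^{-\gamma}$, contrary to Proposition 10.

At these times $V-e_*=\mp(1+o(1))D$, with the minus sign in the first case. Levels converge or diverge at a power rate, so $V$ is at distance $\gtrsim D$ from all of them. By Lemma 6, the point is low and $rS\gtrsim D$. Since $S\min(r,S)=o(D)$,
$$S=o(r),\qquad D=o(r^2),\qquad r,S=t^{o(1)}.$$

Pass to a subsequence in one collar. The radius $r$ cannot have a finite positive limit, since the tame function $S$ would then be comparable to a power of $t$. So the points lie in an inner annulus with $r\to0$, or in the outer annulus with $r\to\infty$. Apply Lemma 5(b) to $V_f-e_*$ and $S$. Both exponents of $t$ must vanish. Throughout this piece of floor, as $r\to0$ or $r\to\infty$ respectively,
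$$V_f-e_*=o(r^2),\qquad S\asymp r^\beta=o(r).\tag{5}$$
At low points above it, the definition of $e$ and the bound on $F$ give
$$|P|^2+|\nabla V|n\lesssim(e-V_f)_++S^2+t^\gamma.\tag{6}$$
Choose $\gamma_1<\gamma/4$. While the right side of (6) is a small multiple of $r^2$, the trajectory remains low.

*Trapping for finite $e_\infty$.* Here $e\le e_*+O(t^\gamma)$. For small $r_0$, (5) and (6) give $|(\log\varrho)'|\le\gamma_1/2$. Going backwards from $\tau_j$, the trajectory therefore never reaches $\varrho=t^{\pm\gamma_1}$.

On any fixed dyadic range of $\varrho$ one has $\mu\gtrsim1$. So crossing that range contributes a definite amount to $\int(|P|^2+\mu)$. The integral up to $\tau_j$ is $O(D(\tau_j))\to0$. Thus the trajectory stays low in the annulus for all small $t$, and $r\to0$ or $r\to\infty$.

*Trapping for infinite $e_\infty$.* Here the annulus is outer. Fix a small $\vartheta>0$. The inequality $\tilde e\le\vartheta^2|Y|^2$ holds at $\tau_j$ for large $j$. Suppose it later becomes an equality while $\tilde e$ is still large. Then (5) gives $|P|^2+\mu\gtrsim\vartheta^2|Y|^2$, and so
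$$(\tilde e-\vartheta^2|Y|^2)'\le-(c-C\vartheta)(|P|^2+\vartheta^2|Y|^2)<0.$$
The inequality therefore persists up to a time independent of $j$. Hence the trajectory stays low in the annulus for all small $t$, with $r\to\infty$ and $e=o(r^2)$.

*Bouncing.* In both cases, (6) now gives $|P|=o(r)$ and $n=o(r)$.

Furthermore $|\nabla V|\gtrsim1$ and $|\nabla V|/r\to\infty$. This is clear if $G$ is unbounded and $\gamma_1$ is small. If $G$ is bounded, it could fail only in the outer annulus, or in the inner annulus around the critical point of $V$. There $V_f$ varies by $\asymp r^2$ over a dyadic range, contrary to (5).

Let $b$ be a marked point tending to $Y_*$ in the inner case, and let $b=0$ in the outer case. Take $\xi=\Gamma+t^ab$, $\ell=t^ar$ and $m=1$. Then $t^{2-a}\ddot\xi=\nabla V+o(|\nabla V|)$, so $g_0\to\infty$, while $u=O(1)$. Together with $S=o(|\nabla V|)$, this gives (B1), (B2) and (B4).

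If the ceiling is hit infinitely often, Lemma 5(b) for the rescaled gap has $\alpha\ge0$. The unscaled gap then satisfies $(\log h)'=a+\alpha+o(1)>0$, which is (B3). This contradicts Lemma 11. ∎

### 6.3 Contact of Infinite Order

Now $a(\Gamma)=\infty$. So $y$ is smaller than every power of $t$, and so is $p$ along a sequence of times.

Rescale with a large fixed $a$, and work in $|Y|\le1$ with $r=|Y|$. Either $G=0$, or $|G|\asymp t^{a_0-a}\to\infty$, where $a_0>1$ is the exponent of $\Gamma$. Let $U_f$ be the restriction of $G\cdot Y$ to a sheet. For large $a$, Lemma 5(a) has three consequences:

- In local units, each sheet converges with its derivatives to a fixed ray from the origin.
- A gap that is at most $r$ somewhere has exponents $\alpha\ge0$ and $\beta\ge1$.
- On each sheet, either $|U_f|\le kr^2/4$, or $|U_f|\asymp t^\alpha|\eta|^\beta$ with $\alpha<0$ and $1\le\beta\le2$. In the latter case the sheet is called *stiff*.

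The last point holds because rescaling adds $2+(\beta-2)a$ to the exponent of $t$ in $\dot\pi_\Gamma\cdot y$, while $k\to\infty$ as $a\to\infty$.

**Lemma 14 (Negative energy).** *For small $t$, $\ \frac14|P|^2+\frac12kr^2<-G\cdot Y$.*

*Proof Summary (Appendix A.4).* In this region, the construction of Lemma 7 gives $e'\le a|e|-c(|P|^2+\mu)$ with no additive error. A positive energy could therefore not be smaller than all powers of $t$ at earlier times. ∎

*Proof of Theorem 1.* By Lemma 14, $G\ne0$, and the trajectory stays in one sector into which the sheets cut the half-plane $G\cdot Y<0$.

Suppose the two sides of this sector have different limit directions. Choose a fixed unit vector $w$ strictly between them. Then $w\cdot p$ increases at reflections, and $w\cdot\dot p\gtrsim t^{a_0-2}$. Thus $w\cdot p\gtrsim t^{a_0-1}$, a contradiction.

So the two sides have the same limit direction. Take as floor the side on which $G\cdot Y$ is more negative. The trajectory is in its collar, with $n=o(r)$ and $-G\cdot Y\le(1+o(1))|U_f|$. By Lemma 14, the floor is stiff and $|P|^2\lesssim|U_f|$.

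Let $T$ be the unit tangent of the floor pointing away from the origin. The quantity $T\cdot P$ is unchanged at the floor. It increases at the ceiling, since the gap widens along $T$. Between reflections,
$$(T\cdot P)'=-T\cdot G+O(r+|P|)+o(|P|^2/r)\asymp|U_f|/r.$$
So $T\cdot P$ increases. It tends to zero along a sequence, and hence is positive.

On any $\tau$-interval of length $cr/\sqrt{|U_f|}$, both $r$ and $U_f$ change by bounded factors. Integrating over the preceding such interval gives $T\cdot P\asymp\sqrt{|U_f|}$. Consequently
$$|\eta|'\asymp t^{\alpha/2}|\eta|^{\beta/2}.$$
If $\beta<2$, this would bring $\eta$ to zero in a finite backward $\tau$-interval. So $\beta=2$.

Since $\eta$ is smaller than every power of $t$, it follows that $T\cdot G=o(|G|)$. By the choice of floor, $\nu-G/|G|\to0$.

Apply Lemma 11 with $\xi=\Gamma$, $\ell=|y|$ and $m=1$. Condition (B1) is Lemma 4. Here $u\asymp t^{\alpha/2}\asymp(\log|\eta|)'$, while $g_0\asymp|G|/r$ exceeds every power of $1/t$. This gives (B2) and (B4). At the ceiling, $(\log h)'\ge\frac12(\log|\eta|)'-O(1)>0$, which is (B3). This final contradiction proves the theorem. ∎

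## 7 Related Work

**Convex Obstacles.** Sinai [17] bounded the number of reflections in a polyhedral angle. Vaserstein [19] and Galperin [5] proved local finiteness for semi-dispersing billiards. Burago, Ferleger and Kononenko [4] obtained uniform bounds under a non-degeneracy condition. Barinov and Ivanov [2] recently extended local finiteness to normed spaces. The monotonicity of the distance momentum $q\cdot v$, as used in [2], is the model for Proposition 8. That monotonicity needs the radial field to point inward, which Lemma 7 replaces. These results hold in all dimensions but exclude focusing walls.

**Focusing Walls.** Halpern [7] and Gruber [6] treated sufficiently smooth strictly convex tables. The analysis of Melrose and Sjöstrand [12] excludes accumulation at smooth boundary points with finite order of contact. Energies like $E$ in Lemma 11 are standard in that setting. Ballard's uniqueness theorem [1] yields local finiteness, by time reversal, for analytic walls with independent normals. King [9] treated planar cusps. Mironov and Yin [14] proved finiteness in strictly convex $C^3$ cones and gave a $C^2$ counterexample, and Bialy and Mironov [3] ask which cones have this property. Theorem 1 places no condition on the curvature, the intersections or the singularities of the walls.

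**Tame Geometry.** Lipschitz fields tangent to subanalytic sets come from the theory of Lipschitz stratifications, due to Mostowski and Parusiński [16]. The present argument also needs a one-sided bound on their derivative. Palamodov [15] used fields with such a bound to prove instability of equilibria. The downhill correction of the energy follows Haraux and Jendoubi [8]. Comparing monotone quantities with powers of the radius is central to the proof of the gradient conjecture [10].

## 8 Conclusion

Reflections cannot accumulate at any point of a subanalytic mirror in three-dimensional space. The table lists the regimes of the proof and the frame in which each becomes bouncing on one floor.

| Regime | Frame $\xi$ | Scale $\ell$ |
|---|---|---|
| Fast convergence | Limit arc $\Gamma+t^aY_*$ | $t^{a+\gamma}$ |
| Slow drift | Center of an annulus | $t^ar$ |
| Infinite order | $\Gamma$ | $\lVert x-\Gamma\rVert$ |

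No uniform bound on the number of reflections is possible, as nearly tangent trajectories in a ball show. Dimensions four and higher are not settled here. Lemma 13 uses that the slow drift follows a curve, and in higher dimensions the drift could follow a surface.

## A Construction of Inward Fields

This appendix proves Lemmas 7 and 14. The constants are chosen in the order $N,A,\kappa,\delta,\epsilon$. The first two are large. Each of the last three is small in terms of its predecessors. For Lemma 7(a), take $\delta=0$.

Choose $N$ so that Lemma 5(a) applies to the gaps and to the coordinates of $Y-b$. Also require that distinct marked points are more than $t^{N/2}$ apart, and that $t^N|\nabla V|\to0$ on $|Y|\le1/t$. Fix a definable $C^2$ cutoff $\chi$ with values in $[0,1]$, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty]$.

### A.1 The Model Field

For small $\epsilon$, every point of $|Y|\le t^{-\epsilon}$ has a bounded nearest marked point. Take $N/\epsilon$ to be an integer, and put
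$$\varphi=\epsilon\sum_{j=1}^{N/\epsilon}\chi(r/t^{j\epsilon}),\qquad F^0=\sum_b\omega_b\big(b'+\varphi\,(Y-b)\big).$$
The second sum runs over the bounded marked points, with weights $\omega_b$ proportional to $|Y-b|^{-2}$ and of sum one.

The function $\varphi$ is within $\epsilon+o(1)$ of $\log r/\log t$ truncated to $[0,N]$. Its derivatives in local units are $O(\epsilon)$. With $b$ the nearest marked point, in local units and with two derivatives,
$$F^0=b'+\varphi\,(Y-b)+O(\epsilon).\tag{7}$$
Indeed, another marked point $b+d$ contributes $\omega_{b+d}(d'-\varphi d)$. If $d$ has exponent $\alpha$, this has size
$$O\big((|\alpha-\varphi|+\epsilon)\min(|d|/r,\,r/|d|)\big).$$
One of the two factors is always $O(\epsilon)$.

An arc with $r\ge t^N$ has velocity $b'+\alpha(Y-b)+o(r)$, where $\alpha$ is the exponent of $r$. So along such arcs
$$Y'=F^0+O(\epsilon r).\tag{8}$$
Two facts follow on every sheet:

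- (i) $F^0\cdot\nu$ differs from the normal velocity by $O(\epsilon r)$.
- (ii) Where $h\le r$, one has $(\partial_\tau+F^0_\eta\partial_\eta)\log h\ge\varphi-O(\epsilon)$.

For $r\ge t^N$, apply (8) to arcs on the sheet. Use tameness, and note that the exponent of $h$ is at least that of $r$.

For $r<t^N$, use Lemma 5(a). An ordinate $f\asymp\pm t^\alpha r^\beta$, measured from $b$, gives the defect $(\alpha+(\beta-1)N)f+O(\epsilon r)$. Either the coefficient vanishes or $f=o(r)$. This proves (i). For large $N$, the bound $h\le r$ forces $\alpha+(\beta-1)N\ge0$ for the exponents of $h$. This proves (ii).

### A.2 Correction in the Collars

On a floor put $\psi=r\,\partial_\eta V_f/\sqrt{r^2+S^2}$. Then $|\psi|\asymp\min(r,S)$, and $\psi$ has bounded derivatives in local units. Define $F_j$ on the $j$-th collar, in the coordinates $(\tau,\eta,n)$, by
$$\partial_\tau+F_j=L+\rho\,n\partial_n,\qquad L=\partial_\tau+\big(F^0_\eta(\text{foot})-\delta\psi\big)\partial_\eta,$$
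$$\rho=\varphi-\chi(h/r)\,\langle\varphi-L\log h\rangle-A\delta.$$
Here $\langle x\rangle=\frac12(x+\sqrt{x^2+t^2})$ is a smoothed positive part. The field $F_j$ is tangent to the floor. It is inward at the ceiling, because $\rho\le L\log h$ there.

The defect in (i) has bounded second derivatives, so its first derivatives are $O(\sqrt\epsilon)$ by interpolation. By (7), $L$ therefore rotates $\nu$ at the rate $O(\delta+\sqrt\epsilon)$. By (ii), $\rho-\varphi=O(\delta+\epsilon)$. Hence, in local units, $F_j-F^0=O(\delta+\sqrt\epsilon)$, with first derivatives $O(\delta+\sqrt\epsilon+\kappa)$.

Put $F_*=F^0-\delta r\nabla V/|\nabla V|$, and write $\cos\phi=\nu\cdot\nabla V/|\nabla V|$. By (i), $F_*$ is inward on a side wherever $\cos\phi\le-0.7$.

Give $F_j$ the weight $w_j=\chi(n/\kappa r)\,\tilde\chi(\cos\phi)$, where the cutoff $\tilde\chi$ is $0$ below $-0.8$ and $1$ above $-0.7$. For part (a), omit $\tilde\chi$. Give $F_*$ the weight $\prod_j(1-w_j)$, and let $F$ be the weighted mean.

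On every side of a sheet, each field with positive weight is inward. So $F$ is inward. Moreover,
$$\nabla F=\varphi I+O\big(\kappa+(\delta+\sqrt\epsilon)/\kappa\big)\ge-\tfrac18.$$
At low points, $F$ equals the single field $F_j$.

### A.3 Estimates along Arcs

*Size.* The bounds in local units give $|F|+|\partial_\tau F|\lesssim1+|Y|$. Now consider a bounded arc.

If $r\to0$, then $F=b'+O(r)\to0$. If $r\asymp1$, then $\varphi=0$, and both $F^0$ and the velocities of the sheets tend to zero. Also $\rho=O(\delta)+o(1)$, since a gap $h\le r$ has nonnegative exponent. So $|F|\lesssim\delta(\min(r,S)+n)+o(1)$ at low points, and $|F|\lesssim\delta r+o(1)$ elsewhere. Since $|\nabla V|\gtrsim r$, this gives $|F|^2\le C\delta^2\mu+o(1)$.

Finally, $\partial_\tau F=F'-(\nabla F)Y'\to0$. For $\delta=0$, these limits and Lemma 2 prove part (a).

*Descent.* It remains to bound
$$\mathcal D=\partial_\tau V+F\cdot\nabla V-V'=(F-Y')\cdot\nabla V.$$
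If $r<t^N$, both $\mathcal D$ and $\mu$ tend to zero. So assume $r\ge t^N$. By linearity, each field in the mean can be treated separately.

For $F_*$, equation (8) gives $\mathcal D\le-\frac12\delta r|\nabla V|$.

For $F_j$ with $-0.8\le\cos\phi\le0.9$, one has $S\asymp|\nabla V|$. The term $-\delta\psi\partial_\eta$ contributes at most $-c\delta r|\nabla V|$. All other terms contribute $O(A\delta\kappa+\sqrt\epsilon)\,r|\nabla V|$.

For $F_j$ with $\cos\phi\ge0.9$, use collar coordinates. The arc satisfies $\eta'=F^0_\eta+O(\epsilon r)$ and $n'\ge(\varphi-O(\epsilon))n$. Also $\partial_\eta V=\partial_\eta V_f+O(|\nabla V|n/r)$. Therefore
$$\mathcal D\le-c\delta S\min(r,S)-(cA-C)\delta|\nabla V|n+O(\epsilon rS),$$
where $c,C$ are independent of $A$. Take $A$ large. The last term is handled as follows.

- If $S\ge r$, or if $n\ge\kappa r/2$, the other terms absorb it.
- If $S<r$, it is $O(r^2)$. This is $\mathrm{err}$ unless the arc is bounded with $r\asymp1$.
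- In that remaining case $\eta'-F^0_\eta\to0$, so the term is in fact $o(1)$.

Thus $\mathcal D\le-c\delta\mu+\mathrm{err}$, which completes the proof of Lemma 7. ∎

### A.4 Proof of Lemma 14

In the setting of Section 6.3, facts (i) and (ii) hold with $\varphi=0$, $F^0=0$ and $o(1)$ in place of $\epsilon$.

Each $V_f$ has the form in Lemma 5(a), with $|V_f|\gtrsim r^2$ and $rS\asymp|V_f|$. Its exponent $\alpha$ of $t$ is zero unless the sheet is stiff. In the stiff case $a_0-a\le\alpha<0$, because $|U_f|\le|G|r$. In particular, $\mu\gtrsim r^2+|V|$ everywhere.

Carry out Appendix A.2 with $\psi=r\operatorname{sign}\partial_\eta V_f$. Since the sheets converge to fixed rays, $|F|+|\partial_\tau F|\le(C\delta+o(1))r$.

At low points, the derivative of $V$ in $\tau$ at fixed $(\eta,n)$ is
$$\alpha V_f+(a_0-a)(V-V_f)+o(\mu)\le\alpha V+o(\mu).$$
Elsewhere, $\partial_\tau V=(a_0-a)V+o(\mu)$. If $G=0$, then $\partial_\tau V=0$ and there are no low points. The terms containing $\delta$ are estimated as in Appendix A.3. So at every point, for some $\alpha\in[1-a,0]$,
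$$\partial_\tau V+F\cdot\nabla V\le\alpha V-c\delta\mu\le a|e|+(a-1)(e-V)_+-c\delta\mu.$$
For small $\delta$, Lemma 9 gives
$$e'\le a|e|-c(|P|^2+\mu).$$

If $e>0$ at one time, then $e\gtrsim t^a$ at all earlier times. This is impossible, since $Y$ and $P$ are smaller than every power of $t$ along a sequence. So $e\le0$. Then $t^ae$ is strictly decreasing, and hence $e<0$. The claim follows from the definition of $e$ and the bound on $F$. ∎
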